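# ON THE DISTAL ZARANKIEWICZ PROBLEM

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fox, Pach, Sheffer, Suk and Zahl, and later Do, bounded the number of edges of a $K_{k,\dots,k}$-free semialgebraic hypergraph, with exponents depending only on the dimensions of the vertex spaces. We prove that the same exponents are valid, up to an arbitrary $\varepsilon>0$, in every distal structure, with dimension replaced by dp-rank. In particular, a $K_{k,k}$-free definable graph on $n$ points of a set of dp-rank $d$ has $O(n^{2d/(d+1)+\varepsilon})$ edges. More generally, we bound the size of covers of arbitrary definable hypergraphs by complete ones, and we prove a density version of the strong Erdős–Hajnal property whose exponents are optimal for graphs. The proof uses no polynomial partitioning, and the sizes of distal cell decompositions do not enter the exponents. It rests on minimising mutual information with respect to coarse pseudofinite dimension.

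## 1. Introduction

Zarankiewicz's problem asks how many edges a hypergraph can have if it contains no complete sub-hypergraph of a given size. When the edge relation is definable in a tame structure, the answer reflects the geometry of that structure. At the linear end, Basit, Chernikov, Starchenko, Tao and Tran [2], and Eleftheriou and Papadopoulos [12], obtained optimal bounds in a range of settings. These bounds fail in the presence of a field. Over the real field they are replaced by the Szemerédi–Trotter theorem and its higher-dimensional extensions [13, 9].

Chernikov, Galvin and Starchenko [6] proposed *distal* structures as the natural setting for incidence bounds of the latter kind. The bounds they prove, and those of Tong [21] for hypergraphs, have the semialgebraic shape. Their exponents, however, come from the size of a cell decomposition or regularity partition of the particular relation. In this paper we show that the semialgebraic exponents themselves hold in every distal structure, once dimension is read as dp-rank.

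We follow the terminology of [12]. Let $r\ge2$. A *grid* in $X_1\times\dots\times X_r$ is a product $B=B_1\times\dots\times B_r$ of non-empty sets $B_i\subseteq X_i$. A relation is *$k$-free* if it contains no grid with all $|B_i|=k$. For a finite grid $B$, we write
$$n_B=\max_i|B_i|\qquad\text{and}\qquad \|B\|=\sum_{i\in[r]}\prod_{l\ne i}|B_l|.$$
The following definition describes our exponents.

**Definition 1.1.** Let $d_1,\dots,d_r\in\mathbb N_{>0}$. A tuple $c=(c_1,\dots,c_r)$ is *admissible* if there are $\lambda_1,\dots,\lambda_r\ge0$ with sum $1$, such that
$$c_i=d_i-\lambda_i(d_i-1),\qquad i\in[r].$$

Note that $1\le c_i\le d_i$. If all $d_i=d$, we may take all $c_i=\frac{(r-1)d+1}{r}$.

**Throughout, $\mathcal M=\langle M,\dots\rangle$ is a distal $\mathcal L$-structure, $X_1,\dots,X_r$ are definable sets with $\operatorname{dp-rk}(X_i)\le d_i$, and $\mathcal E=\{E_b\}_{b}$ is a definable family of relations $E_b\subseteq\prod_{i\in[r]}X_i$. All grids are taken in $\prod_i X_i$.** Distality and dp-rank are recalled in Section 2.1.

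### 1.1. Semialgebraic Zarankiewicz

We first state the bounds to be generalised.

**Fact 1.2** ([13, Theorem 1.1], [9, Theorem 1.7]). *Let $E\subseteq\prod_{i\in[r]}\mathbb R^{d_i}$ be semialgebraic, with all $d_i\ge2$. Fix $k$ and $\varepsilon>0$, and let $B$ range over the finite grids with $E\cap B$ $k$-free.*

1. *If $r=2$, $m=|B_1|$ and $n=|B_2|$, then*
$$|E\cap B|=O\Big(m^{\frac{d_2(d_1-1)}{d_1d_2-1}+\varepsilon}\,n^{\frac{d_1(d_2-1)}{d_1d_2-1}}+m+n\Big).$$
2. *If all $d_i=d$, then $|E\cap B|=O\big(n_B^{\,r-\frac{r}{(r-1)d+1}+\varepsilon}\big)$.*

Tidor and Yu [20] removed the $\varepsilon$. All these proofs use polynomial partitioning, which depends on Bézout-type estimates that fail already for o-minimal structures (see [3]).

*Remark* 1.3. For points in the plane over an o-minimal field, the corresponding bounds are due to Basu and Raz [4] and to [6]. In higher dimensions, [6] combined with Anderson's cell decompositions [1] gives Fact 1.2(1) with $d_1$ replaced by $2d_1-2$ in o-minimal expansions of groups, and by $2d_1-1$ in weakly o-minimal theories. For general distal structures, [21] proves the bounds of Fact 1.2 with $(d_1,\dots,d_r)$ replaced by the exponents of an equitable distal regularity lemma for $E$, and poses the problem of computing these exponents.

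### 1.2. Distal Zarankiewicz

Our main results are the following.

**Theorem A** (5.2). *Let $r=2$ and $\varepsilon>0$. There is $\alpha\in\mathbb R_{>0}$ such that for all $b$ and $k$, and every finite grid $B$ with $E_b\cap B$ $k$-free,*
$$|E_b\cap B|\le \alpha k\,(m+n)^{\varepsilon}\Big(m^{\frac{d_2(d_1-1)}{d_1d_2-1}}\,n^{\frac{d_1(d_2-1)}{d_1d_2-1}}+m+n\Big),$$
*where $m=|B_1|$ and $n=|B_2|$. The first summand is omitted if $d_1=d_2=1$.*

**Theorem A′** (5.2). *Let $\varepsilon>0$. There is $\alpha\in\mathbb R_{>0}$ such that for all $b$ and $k$, every admissible $c$, and every finite grid $B$ with $E_b\cap B$ $k$-free,*
$$|E_b\cap B|\le\alpha k\,n_B^{\varepsilon}\,|B|\max_{i}|B_i|^{-1/c_i}.$$
*In particular, if all $d_i=d$, then $|E_b\cap B|\le\alpha k\,n_B^{\,r-\frac r{(r-1)d+1}+\varepsilon}$.*

In the language of [12], these statements are *parametric*, since $\alpha$ does not depend on $b$. They are also *local*, since only $E_b\cap B$ is assumed to be $k$-free.

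*Remark* 1.4. We note the following:

1. If $\mathcal M$ is distal and dp-minimal, then $\operatorname{dp-rk}(M^d)\le d$ by [17], so we may take $X_i=M^{d_i}$. This covers the $p$-adic fields and all dp-minimal expansions of linear orders, among them o-minimal structures, models of weakly o-minimal theories and real closed valued fields [11, 19].
2. Whenever $d_1,d_2\le2$, we obtain the Szemerédi–Trotter exponent $4/3$, which is optimal. Whenever all $d_i=1$, we obtain the almost linear bound $\alpha k\,n_B^\varepsilon\|B\|$.
3. Distality cannot be weakened to NIP. The plane over $\overline{\mathbb F}_p$ has dp-rank $2$, and it contains $n$ points and $n$ lines with $n^{3/2}$ incidences, for arbitrarily large $n$.

### 1.3. Complete subgrids

Theorem A′ follows from a covering theorem which needs no freeness assumption. Covers of this kind were obtained for semialgebraic relations by Do [10].

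**Theorem B** (5.1). *Let $\varepsilon>0$. There is $\alpha\in\mathbb R_{>0}$ such that for every $b$, every admissible $c$ and every finite grid $B$, the set $E_b\cap B$ is a union of grids $B^1,\dots,B^q$ with*
$$\sum_{p\in[q]}\|B^p\|\le\alpha\,n_B^{\varepsilon}\,|B|\max_i|B_i|^{-1/c_i}.$$

Chernikov and Starchenko [8] proved that a dense relation definable in a distal structure contains a large definable grid. We give explicit exponents for the dependence on the density. For the semialgebraic case with one $\lambda_i=1$, see [20].

**Theorem C** (5.3). *There is a finite set $\Xi$ of formulas with the following property. For every $\varepsilon>0$ there is $\gamma>0$ such that, whenever $c$ is admissible, $0<\rho\le1$, and $B$ is a finite grid with $|E_b\cap B|\ge\rho|B|$, there are instances $\Delta_1,\dots,\Delta_r$ of formulas in $\Xi$ with*
$$\Delta_1\times\dots\times\Delta_r\subseteq E_b\qquad\text{and}\qquad|\Delta_i\cap B_i|\ge\gamma\,\rho^{\,c_i+\varepsilon}|B_i|\quad(i\in[r]).$$

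For $r=2$ and $d_1=d_2=d$, these exponents are optimal for every $d$ and every admissible $c$ (Proposition 5.4).

**On the methods.** We pass to a generic edge of a pseudofinite grid, and name parameters until its coordinates become almost independent. Each unit of correlation that is removed costs some dimension in each coordinate, and the exponents record the rate of exchange. Naming the cells of a cutting would give a rate that depends on the formula. We use a cutting only to exhibit a small, definably witnessed part of the correlation. We then replace the coordinates by conjugates which still satisfy the witnessing formula and are as little correlated as possible. A Key Lemma shows that such conjugates can be named at the rate given by dp-rank.

Coarse dimension is taken from Hrushovski [15]; see [5] for its use in incidence problems. Applying cuttings one coordinate at a time is in the spirit of [8], and deducing Zarankiewicz bounds from large complete subgrids is in the spirit of [10, 20]. The independent copies in the Key Lemma are a form of dependent random choice; compare [16], where forbidden induced subgraphs yield Kővári–Sós–Turán bounds. Minimising information subject to a constraint is the idea of Shannon's rate–distortion function, and testing a minimiser against its own independent copies is familiar from [14].

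**Structure of the paper.** Section 2 collects the background and introduces blurrings. In Section 3 we prove the Key Lemma, which is the only place where dp-rank is used. In Section 4 we prove a pseudofinite version of our results, and in Section 5 we deduce Theorems A–C. Section 6 lists some open questions.

## 2. Preliminaries and first results

### 2.1. Distality and dp-rank

We write $[q]=\{1,\dots,q\}$, and use notation such as $a_{<i}$ and $a_{\ne i}$ for subtuples. We add constants for the parameters defining the $X_i$ and $\mathcal E$. An *instance* of a formula $\chi(x;y)$ is a set $\chi(u)=\{a:\ \models\chi(a;u)\}$. Given a finite set $\Phi(x;y)$ of formulas, a parameter $h$ *crosses* a set $\Delta$ if some $\varphi(x;h)$, $\varphi\in\Phi$, takes both truth values on $\Delta$.

Distality was introduced by Simon [19]. By [7], it is equivalent to the following property. For every $\varphi(x;y)$ there is a formula $\psi$ such that, for every finite set $H$ of at least two parameters, every point lies in an instance of $\psi$ over $H$ that is crossed by no member of $H$. Distal structures are NIP. Apart from this, we use distality only through the cutting lemma.

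**Fact 2.1** ([6, Theorem 3.2 and Remark 3.3]; see also [8]). *For every finite set $\Phi(x;y)$ of formulas there are a formula $\chi$ and $C\in\mathbb N_{>0}$ with the following property. For every finite set $H$ of parameters and every integer $Q\ge2$, there is a set $U$ with $|U|\le Q^C$, such that the sets $\chi(u)$, $u\in U$, cover $M^{|x|}$, and each of them is crossed by at most $|H|/Q$ members of $H$.*

We call $U$ a *$1/Q$-cutting* for $H$. The case of several formulas follows from that of one by taking common refinements. The value of $C$ will not affect our exponents.

A $\emptyset$-definable set $X$ has *dp-rank at most $d$* if the following holds in a monster model: whenever $d+1$ sequences are mutually indiscernible over a set $A$, and $a\in X$, one of the sequences is indiscernible over $Aa$.

**Lemma 2.2.** *Let $\operatorname{dp-rk}(X)\le d$, and let $\varphi_0,\dots,\varphi_d$ be formulas. There is $N\in\mathbb N$ for which no array $(h_{i,j}:0\le i\le d,\ j\in[N])$ has the following property: for all $j_0,\dots,j_d\in[N]$, some $a\in X$ satisfies*
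$$\bigwedge_{i=0}^d\Big(\varphi_i(a;h_{i,j_i})\wedge\bigwedge_{j<j_i}\neg\varphi_i(a;h_{i,j})\Big).$$

*Proof.* The property passes to subarrays. If such arrays existed for all $N$, then Ramsey's theorem and compactness would give one with infinite, mutually indiscernible rows. No row is indiscernible over the point $a$ corresponding to $j_0=\dots=j_d=2$. □

### 2.2. Coarse dimension

Let $\mathbb V$ be the structure of hereditarily finite sets over $M$, where the elements of $M$ are treated as atoms. We equip it with membership, the structure of $\mathcal M$, and a well-ordering $\prec$. Finite tuples, natural numbers and cardinalities are definable in $\mathbb V$.

*In the rest of this section and in Sections 3–4, we work in a sufficiently saturated elementary extension $\mathbb V^*$ of $\mathbb V$, with a constant for a fixed nonstandard natural number $n$. Types and definability refer to $\mathbb V^*$, and $A$ denotes a finite tuple of parameters.*

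The finite sets in the sense of $\mathbb V^*$ are called *hyperfinite*. Fact 2.1 and Lemma 2.2 remain true in $\mathbb V^*$ for $\mathcal L$-formulas, with $H$ hyperfinite and $Q$ possibly nonstandard. We always use the $\prec$-least cutting, so that it is definable from $H$ and $Q$.

For a non-empty hyperfinite set $K$ and an element $a$, let
$$\delta(K)=\operatorname{st}\frac{\log|K|}{\log n},\qquad \delta(a/A)=\inf\{\delta(K): a\in K,\ K\text{ hyperfinite and }A\text{-definable}\}.$$
*All elements whose dimension we take are assumed to have finite dimension over $A$.* The value $\delta(a/A)$ depends only on $\operatorname{tp}(a,A)$. It does not increase when $A$ grows, and it vanishes if $a\in\operatorname{dcl}(A)$. The following properties are standard [15, 5]; we include the short proofs.

**Fact 2.3.**

1. *(Additivity) $\delta(aa'/A)=\delta(a/Aa')+\delta(a'/A)$.*
2. *(Extension) For all $a$ and $e$, there is $a'\equiv_Aa$ with $\delta(a'/Ae)=\delta(a/A)$.*
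3. *Every non-empty $A$-definable hyperfinite set $K$ with $\delta(K)<\infty$ contains some $a$ with $\delta(a/A)=\delta(K)$.*

*Proof.* (1) Take rationals $s>\delta(a/Aa')$ and $s'>\delta(a'/A)$. There is an $A$-definable set containing $(a,a')$, with at most $n^{s'}$ non-empty fibers over the second coordinate, each of size at most $n^s$. This gives $\le$. Conversely, let $K\ni(a,a')$ be $A$-definable, and let $s<\delta(a/Aa')$ be rational. Then $a'$ lies in the $A$-definable set of points whose fiber in $K$ has size at least $n^s$. This set has at most $|K|/n^s$ elements, which gives $\ge$.

(2) and (3) follow from saturation, since a set is not covered by finitely many sets of smaller dimension. □

Define the *mutual information* by
$$I(a;e/A)=\delta(a/A)-\delta(a/Ae),$$
and write $a\perp_Ae$ if it is zero. By additivity, $I$ is symmetric and non-negative, and it satisfies the chain rule
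$$I(a;ee'/A)=I(a;e/A)+I(a;e'/Ae).$$
We use these properties freely. For $a=(a_1,\dots,a_r)$, the *total correlation* is
$$\operatorname{TC}(a/A)=\sum_i\delta(a_i/A)-\delta(a/A)\ \ge0.$$
For each $i$, we have
$$\operatorname{TC}(a/A)=\operatorname{TC}(a_{\ne i}/A)+I(a_i;a_{\neq i}/A).\tag{1}$$

### 2.3. Blurrings

The next notion corresponds to passing each coordinate of a random tuple through its own independent noisy channel.

**Definition 2.4.** A tuple $w=(w_1,\dots,w_r)$ is a *blurring* of $a=(a_1,\dots,a_r)$ over $A$ if
$$\delta(w/Aa)=\sum_i\delta(w_i/Aa_i).$$
Some of the $w_i$ may be empty tuples.

**Lemma 2.5.** *Let $w$ be a blurring of $a$ over $A$.*

1. *Suppose $w_i'\perp_{Aw_i}(a,w)$, and let $w'$ be obtained from $w$ by replacing $w_i$ with $w_i'$. Then $w'$ is a blurring of $a$ over $A$, and*
$$\operatorname{TC}(w'/A)\le\operatorname{TC}(w/A),\qquad I(a_i;w_i'/A)\le I(w_i;w_i'/A).$$
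2. *Let $e_i=I(a_i;w/A)-I(a_i;w_i/A)\ge0$. Then*
$$\operatorname{TC}(a/A)-\operatorname{TC}(a/Aw)=\operatorname{TC}(w/A)+\sum_ie_i\ \le\ r\sum_iI(a_i;w_i/A).$$

*Proof.* (1) The inequality $\le$ in Definition 2.4 always holds. Equality is equivalent to the two conditions
$$w_i\perp_{Aa_i}(a,w_{\ne i}),\qquad\delta(w_{\ne i}/Aa)=\sum_{l\ne i}\delta(w_l/Aa_l).$$
By the chain rule, $(w_i,w_i')\perp_{Aa_i}(a,w_{\ne i})$, so $w'$ is a blurring. Next,
$$I(w_i';w_{\ne i}/A)\le I(w_iw_i';w_{\ne i}/A)=I(w_i;w_{\ne i}/A),$$
which gives the first inequality by equation (1). Finally, $I(w_i';a_i/A)\le I(w_i';aw/A)=I(w_i';w_i/A)$.

(2) Since $w$ is a blurring,
$$I(a;w/A)=\delta(w/A)-\sum_i\delta(w_i/Aa_i)=\sum_iI(a_i;w_i/A)-\operatorname{TC}(w/A).$$
Substituting this in
$$\operatorname{TC}(a/A)-\operatorname{TC}(a/Aw)=\sum_iI(a_i;w/A)-I(a;w/A)$$
gives the equality. The inequality follows from $I(a_i;w/A)\le I(a;w/A)\le\sum_lI(a_l;w_l/A)$. □

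## 3. The Key Lemma

Suppose that a point $a$ lies in a definable set with parameter $z$. We show that a point of the same set can be produced from $a$ alone, while retaining little information about $a$. The bound does not depend on the defining formula.

**Lemma 3.1** (Key Lemma). *Let $X$ be $\emptyset$-definable in $\mathcal M$, with $\operatorname{dp-rk}(X)\le d$, and let $R(x;y)$ be an $\mathcal L$-formula. Suppose $a\in X$ and $R(a;z)$ holds. Then for every $e$ and every $\eta>0$, there is $a'\equiv_Aa$ such that*
$$R(a';z),\qquad a'\perp_{Aa}(z,e),\qquad I(a;a'/A)\le d\cdot I(a;z/A)+\eta.$$

The idea is to resample $a$ over $d$ independent copies of $z$. If the new point never lies in the set given by a further copy, we obtain $d$ rows of an array as in Lemma 2.2. A chain of small cuttings around $a$ provides the remaining row.

*Proof.* By extension over $Aaz$, it is enough to find $a'$ with $a'\perp_{Aa}z$ in place of $a'\perp_{Aa}(z,e)$. Suppose there is no such $a'$, and put $\iota=I(a;z/A)$.

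Let $\chi$ and $C$ be given by Fact 2.1 for $R$. Let $N$ be given by Lemma 2.2 for $\varphi_0=\neg\chi$ and $\varphi_1=\dots=\varphi_d=R$. Fix a rational $\sigma>0$ with $C\sigma\le\eta/N$.

**Step 1: a chain of cuttings.** Let $K_0\ni z$ be an $A$-definable hyperfinite set of finite dimension. Given $K_{l-1}$, take the $1/\lceil n^\sigma\rceil$-cutting for $K_{l-1}$. Let $u_l$ be its $\prec$-least element with $a\in\chi(u_l)$, and let $K_l$ be the set of members of $K_{l-1}$ that cross $\chi(u_l)$. The $l$-th cutting is $Au_{<l}$-definable, so
$$u_l\in\operatorname{dcl}(Aa),\qquad\delta(u_l/Au_{<l})\le\eta/N.$$
Since $|K_l|\le n^{-\sigma}|K_{l-1}|$, there is $L\in\mathbb N$ with $K_L=\emptyset$. Thus no member of $K_0$ crosses $\bigcap_{l\le L}\chi(u_l)$.

**Step 2: independent copies.** By extension, choose $z_1,z_2,\dots$ with
$$z_p\equiv_{Aa}z,\qquad\delta(z_p/Aaz_{<p})=\delta(z/Aa).$$
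For a finite set $S$ of indices, write $z_S=(z_p)_{p\in S}$. Then $\delta(z_S/Aa)=|S|\,\delta(z/Aa)$. For $|S|=d$ and $0\le l\le L$, put
$$g_{S,l}=(z_S,u_{\le l}),\qquad f_S(l)=\delta(u_{\le l}/Az_S).$$
Since $\delta(z_S/A)\le d\,\delta(z/A)$, we have
$$I(a;g_{S,l}/A)\le d\iota+f_S(l).\tag{2}$$

**Claim.** *Let $g=g_{S,l}$, where $f_S(l)\le\eta$, and let $p\notin S$. If $a'\equiv_{Ag}a$ and $a'\perp_{Ag}(a,z_p)$, then $\neg R(a';z_p)$.*

*Proof of Claim.* We have $z_p\perp_{Aa}g$ and $z_p\perp_{Aag}a'$, and hence $a'\perp_{Aa}z_p$. Moreover, by (2),
$$I(a;a'/A)\le I(a;ga'/A)=I(a;g/A)\le d\iota+\eta.$$
Choose $a''$ with $(a,z,a'')\equiv_A(a,z_p,a')$. If $R(a';z_p)$ held, then $a''$ would be an element of the kind we assumed not to exist. □

Every $a'\equiv_{Ag_{S,L}}a$ lies in $\bigcap_{l\le L}\chi(u_l)$. As $z_p\in K_0$ and $R(a;z_p)$, Step 1 shows that such an $a'$ satisfies $R(a';z_p)$ for all $p$. By the Claim and extension, $f_S(L)>\eta$.

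The function $f_S$ starts at $0$ and is non-decreasing, with increments at most $\eta/N$. So it increases strictly at $N$ or more indices. Let $J_S\subseteq[L]$ consist of the first $N$ of them. For $l\in J_S$,
$$f_S(l-1)\le\eta\qquad\text{and}\qquad\delta(u_l/Ag_{S,l-1})>0.\tag{3}$$
There are finitely many possibilities for $J_S$. By Ramsey's theorem, there is a set $W$ of $dN$ indices such that $J_S$ is the same set $J$ for all $d$-element sets $S\subseteq W$.

**Step 3: the array.** Fix a $d$-element set $S\subseteq W$ and $l\in J$, and put $g=g_{S,l-1}$. Take $a'\equiv_{Ag}a$ with $a'\perp_{Ag}a$. Let $u_l'$ be the $\prec$-least element of the $l$-th cutting with $a'\in\chi(u_l')$. By (3),
$$\delta(u_l/Aga')=\delta(u_l/Ag)>0,$$
so $u_l'\ne u_l$. We may assume $u_l\prec u_l'$. Indeed, otherwise we replace $a'$ by an element $a''$ with $(a,a'')\equiv_{Ag}(a',a)$. It follows that $a'\notin\chi(u_l)$.

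By extension over $Aga$, we may further assume $a'\perp_{Ag}(a,z_W)$. Denote this point by $a_{S,l}$. Since $a_{S,l}\equiv_{Ag}a$, and by the Claim, it lies in $X$ and satisfies:

- for $p\in W$, $R(a_{S,l};z_p)$ holds if and only if $p\in S$;
- $a_{S,l}\notin\chi(u_l)$, and $a_{S,l}\in\chi(u_{l'})$ for all $l'<l$.

Take $(u_l)_{l\in J}$, in increasing order of $l$, as row $0$. Split $(z_p)_{p\in W}$ into $d$ further rows of length $N$. The points $a_{S,l}$ show that this array has the property excluded by Lemma 2.2, a contradiction. □

## 4. Pseudofinite Zarankiewicz

*In this section we fix $b$, and assume that it belongs to $A$. We suppress it from formulas. It is counted among the parameter variables whenever Fact 2.1 or Lemma 3.1 is applied, so no formula or constant below depends on it.*

### 4.1. Cells

We define finite sets $\Phi_i(x_1,\dots,x_i;y_{i+1},\dots,y_r)$ of $\mathcal L$-formulas, by downward recursion on $i$. Let $\Phi_r$ consist of the formula defining $E_b$. Given $\Phi_i$, let $\chi_i(x_i;y_i)$ and $C_i$ be provided by Fact 2.1, with $x_i$ as the object variable and all other variables as parameters. Let $\Phi_{i-1}$ consist of the formulas
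$$\psi^+:=\exists x_i\,\big(\chi_i(x_i;y_i)\wedge\psi\big),\qquad\psi^-:=\exists x_i\,\big(\chi_i(x_i;y_i)\wedge\neg\psi\big),\qquad\psi\in\Phi_i.$$
The formula
$$R_i(x_{<i},y_{\ge i}):=\bigvee_{\psi\in\Phi_i}(\psi^+\wedge\psi^-)$$
says that $(x_{<i},y_{>i})$ crosses $\chi_i(y_i)$.

We carry out this construction for every ordering of the $r$ coordinates, and let $\Xi$ be the finite set of all the resulting formulas $\chi_i$. By a *cell* we mean an instance of a formula in $\Xi$.

### 4.2. Removing correlation

The next proposition says that, unless an edge already lies in a cheap product of cells inside $E_b$, a small amount of its correlation can be removed at the right rate.

**Proposition 4.1.** *For every $0<\varepsilon<1$ there is $\tau>0$ such that, for all $A$, all $a=(a_1,\dots,a_r)\in E_b$ and all $j\in[r]$, one of the following holds.*

(a) *There are a tuple $u$ with $\delta(u/A)\le\varepsilon$, and $Au$-definable cells $\Delta_i$, such that $a\in\prod_i\Delta_i\subseteq E_b$.*

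(b) *There is a tuple $v$ such that $t:=\operatorname{TC}(a/A)-\operatorname{TC}(a/Av)$ satisfies $\tau\le t\le\varepsilon$, and*
$$I(a_j;v/A)\le(1+\varepsilon)t,\qquad I(a_i;v/A)\le(d_i+\varepsilon)t\quad(i\ne j).$$

*Proof.* After reordering the coordinates, we may assume $j=r$. Let $d=\max_id_i$. Choose rationals $\tau_1>\dots>\tau_r>0$, successively small enough, so that the numbers $\kappa_s=\sum_{i>s}C_i\tau_i$ satisfy
$$r^2(d+1)\kappa_0\le\varepsilon,\qquad\kappa_s\le\varepsilon\tau_s/4\quad(s\in[r]).$$
Put $\tau=\tau_r/2$ and $\xi=\varepsilon\tau_r/(4r)$.

Choose $A$-definable hyperfinite sets $P_i\ni a_i$ with $\delta(P_i)\le\delta(a_i/A)+\xi$. For $i=r,\dots,1$, let $U_i$ be the $1/\lceil n^{\tau_i}\rceil$-cutting, with respect to $\Phi_i$, for
$$H_i=P_1\times\dots\times P_{i-1}\times U_{i+1}\times\dots\times U_r.$$
Each $U_i$ is $A$-definable, and $\delta(U_i)\le C_i\tau_i$. Let $u_i$ be the $\prec$-least element of $U_i$ with $a_i\in\Delta_i:=\chi_i(u_i)$. Then $u_i\in\operatorname{dcl}(Aa_i)$ and $\delta(u/A)\le\kappa_0\le\varepsilon$.

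Call $i$ *crossed* if $R_i(a_{<i},u_{\ge i})$ holds. The index $1$ is not crossed. Indeed, $\delta(H_1)\le\kappa_1<\tau_1$, so no member of $H_1$ crosses $\Delta_1$.

**Claim 1.** *If none of $1,\dots,i$ is crossed, then every $\psi(x_{\le i};u_{>i})$, $\psi\in\Phi_i$, has constant truth value on $\Delta_1\times\dots\times\Delta_i$.*

*Proof of Claim 1.* By induction on $i$, the case $i=0$ being trivial. Since $i$ is not crossed, one of $\psi^+,\psi^-$ fails at $(a_{<i},u_{\ge i})$. By the inductive hypothesis, it fails throughout $\Delta_1\times\dots\times\Delta_{i-1}$, as needed. □

If no index is crossed, Claim 1 with $i=r$ gives (a). So let $s\ge2$ be the least crossed index. Since $R_s$ is a Boolean combination of formulas in $\Phi_{s-1}$, Claim 1 shows that
$$R_s(x_{<s},u_{\ge s})\ \text{ holds throughout }\ \Delta_1\times\dots\times\Delta_{s-1}.\tag{4}$$
Let $\mathcal W$ be the set of all blurrings of $a$ over $A$ of the form
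$$w=(w_1,\dots,w_{s-1},u_s,\dots,u_r),\qquad\text{with } w_i\equiv_Aa_i\ (i<s)\ \text{ and }\ R_s(w).$$
Let $\Theta=\inf_{w\in\mathcal W}\operatorname{TC}(w/A)$.

**Claim 2.** *The set $\mathcal W$ is non-empty, and $\tau_s/2\le\Theta\le\kappa_0$.*

*Proof of Claim 2.* For $i<s$, choose successively $w_i\equiv_{Au_i}a_i$ with $w_i\perp_{Au_i}(a,w_{<i})$. For $i\ge s$, put $w_i=u_i$. Then $w$ is a blurring of $a$, and $w\in\mathcal W$ by (4). For each $i$ we have $I(a_i;w_i/A)\le\delta(u_i/A)$. Hence
$$\operatorname{TC}(w/A)\le\sum_i\delta(w_i/A)-\delta(w/Aa)=\sum_iI(a_i;w_i/A)\le\kappa_0.$$

Now let $w\in\mathcal W$ be arbitrary. The tuple $(w_{<s},u_{>s})$ belongs to $H_s$ and crosses $\Delta_s$. The set of such tuples is $Au_s$-definable, and has at most $n^{-\tau_s}|H_s|$ elements. Thus
$$\delta(w_{<s}/Au_{\ge s})\le\delta(H_s)-\tau_s\le\sum_{i<s}\delta(w_i/A)+r\xi+\kappa_s-\tau_s.$$
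Therefore $\operatorname{TC}(w/A)\ge\sum_{i<s}\delta(w_i/A)-\delta(w_{<s}/Au_{\ge s})\ge\tau_s/2$. □

**Claim 3.** *There is $w\in\mathcal W$ with $I(a_i;w_i/A)\le d_i\Theta+\xi$ for all $i<s$.*

*Proof of Claim 3.* Let $\eta=\xi/(d+1)$, and start with $w\in\mathcal W$ such that $\operatorname{TC}(w/A)\le\Theta+\eta$. We treat $i=1,\dots,s-1$ in turn.

Apply the Key Lemma to the point $w_i\in X_i$ and the formula $R_s$, with $z=w_{\ne i}$ and $e=a$. By (1), $I(w_i;w_{\ne i}/A)\le\Theta+\eta$. So we obtain $w_i'\equiv_Aw_i$, which satisfies $R_s$ together with $w_{\neq i}$, such that
$$w_i'\perp_{Aw_i}(a,w),\qquad I(w_i;w_i'/A)\le d_i(\Theta+\eta)+\eta\le d_i\Theta+\xi.$$
Replace $w_i$ by $w_i'$. By Lemma 2.5(1), the new tuple lies in $\mathcal W$, its total correlation is still at most $\Theta+\eta$, and it satisfies the required bound at $i$. The other coordinates are unchanged. □

Take $w$ as in Claim 3, and let $v$ be obtained from it by replacing $u_s$ with the empty tuple. By Lemma 2.5(1), $v$ is a blurring of $a$. Let $t$ be as in (b), and put $e_i=I(a_i;v/A)-I(a_i;v_i/A)\ge0$. By Lemma 2.5(2),
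$$t=\operatorname{TC}(v/A)+\sum_ie_i.$$
Since $u_s\in\operatorname{dcl}(Aa_s)$, we have $e_s=I(a_s;v/A)\ge I(u_s;v/A)$. By (1), it follows that $\operatorname{TC}(v/A)+e_s\ge\operatorname{TC}(w/A)\ge\Theta$. Hence
$$t\ge\Theta+\sum_{i\ne s}e_i\qquad\text{and}\qquad t\ge e_s.$$
In particular $t\ge\tau_s/2\ge\tau$, and both $\xi$ and $\kappa_s$ are at most $\varepsilon t$. We now bound $I(a_i;v/A)$.

- If $i<s$, then $I(a_i;v/A)\le d_i\Theta+\xi+e_i\le(d_i+\varepsilon)t$.
- If $i=s$, then $I(a_i;v/A)=e_s\le t$.
- If $i>s$, then $I(a_i;v/A)\le\delta(u_i/A)+e_i\le\kappa_s+t\le(1+\varepsilon)t$.

As $j=r\ge s$, these are the required inequalities. Finally, each $I(a_i;v_i/A)$ is at most $(d+1)\kappa_0$. So Lemma 2.5(2) gives $t\le r^2(d+1)\kappa_0\le\varepsilon$. □

### 4.3. Iteration

We now let each coordinate play the role of $j$ for a prescribed share of the total correlation.

**Proposition 4.2.** *Let $a\in E_b$, let $c$ be admissible, and let $\varepsilon>0$. There are $A'\supseteq A$ and $A'$-definable cells $\Delta_i$, with $a\in\prod_i\Delta_i\subseteq E_b$, such that for every $i$,*
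$$\delta(a_i/A')-\operatorname{TC}(a/A')\ \ge\ \delta(a_i/A)-c_i\operatorname{TC}(a/A)-\varepsilon.$$

*Proof.* Let $T=\operatorname{TC}(a/A)$, and let $\lambda_1,\dots,\lambda_r$ be as in Definition 1.1. Fix a small $\eta>0$.

We proceed in phases $j=1,\dots,r$. In phase $j$, we repeatedly apply Proposition 4.1 over the current base, with this $j$ and with $\eta$ in place of $\varepsilon$. If (a) holds, the whole process stops. If (b) holds, we add $v$ to the base. Let $t_j$ be the total decrease of the total correlation of $a$ during phase $j$. The phase ends as soon as $t_j>\lambda_jT$.

Each application of (b) decreases the total correlation by an amount in $[\tau,\eta]$. So every phase is finite, and $t_j\le\lambda_jT+\eta$. The $r$ phases cannot all end, since then $\sum_jt_j>T$. Hence (a) holds at some base $A''$. Put $t_j=0$ for the phases not reached.

We have $\operatorname{TC}(a/A'')=T-\sum_jt_j$, and
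$$\delta(a_i/A)-\delta(a_i/A'')\le t_i+d_i\sum_{j\ne i}t_j+\eta T.$$
Adding these, and using $c_i=1+(d_i-1)(1-\lambda_i)$, we get
$$\delta(a_i/A)-\delta(a_i/A'')+\operatorname{TC}(a/A'')\le T+(d_i-1)\sum_{j\ne i}t_j+\eta T\le c_iT+\eta(T+rd_i).$$
Let $u$ be given by (a), and put $A'=A''u$. Naming $u$ lowers $\delta(a_i/A'')$ by at most $\eta$, and raises the total correlation by at most $\eta$. The result follows if $\eta$ is small enough. □

**Corollary 4.3.** *Let $B$ be a hyperfinite grid with $\delta(B)<\infty$. Let $F\subseteq E_b\cap B$ be non-empty and hyperfinite, and put $\beta=\delta(B)-\delta(F)$. For every admissible $c$ and $\varepsilon>0$, there are cells $\Delta_i$ with $\prod_i\Delta_i\subseteq E_b$, and a hyperfinite grid $B'\subseteq B\cap\prod_i\Delta_i$ meeting $F$, such that for every $i$,*
$$\delta(B_i')\ \ge\ \delta(F\cap B')-\sum_{l\ne i}\delta(B_l')\ \ge\ \delta(B_i)-c_i\beta-\varepsilon.$$

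*Proof.* Let $A=(b,B,F)$, and take $a\in F$ with $\delta(a/A)=\delta(F)$. Put $f_i=\delta(B_i)-\delta(a_i/A)\ge0$, so that $\operatorname{TC}(a/A)=\beta-\sum_lf_l$. Since $c_i\ge1$,
$$\delta(a_i/A)-c_i\operatorname{TC}(a/A)\ge\delta(B_i)-c_i\beta.$$
Apply Proposition 4.2 with $\varepsilon/r$. Choose $A'$-definable sets $B_i'$ with $a_i\in B_i'\subseteq B_i\cap\Delta_i$ and $\delta(B_i')\le\delta(a_i/A')+\varepsilon/r$. Then
$$\delta(F\cap B')\ge\delta(a/A')=\sum_{l\ne i}\delta(a_l/A')+\delta(a_i/A')-\operatorname{TC}(a/A'),$$
which yields the second inequality. The first holds because $F\cap B'\subseteq B'$. □

## 5. Distal Zarankiewicz

We return to finite grids in $\mathcal M$. In Theorems B and C we may assume that $\varepsilon<1$ is rational, and that $c$ is a fixed rational tuple. Indeed, finitely many rational admissible tuples approximate all the others, and the error is absorbed in $\varepsilon$. The inequalities below are then first-order statements in $\mathbb V$. So if one of them has counterexamples for arbitrarily large $n$, it has a counterexample in $\mathbb V^*$ with $n$ nonstandard, and Section 4 applies with this $n$.

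### 5.1. Covers and Zarankiewicz bounds

**Theorem 5.1.** *Theorem B holds.*

*Proof.* We first show that there is $n_0$ with the following property.

$(*)$ Let $B$ be a finite grid with $n_B\ge n_0$. Let $\emptyset\ne F\subseteq E_b\cap B$, and put $\rho=|F|/|B|$. Then there is a grid $B'\subseteq E_b\cap B$ such that
$$|F\cap B'|\ \ge\ n_B^{-\varepsilon/2}\,\rho^{c_i}\,|B_i|\prod_{l\ne i}|B_l'|\qquad(i\in[r]).$$

If not, there is a counterexample in $\mathbb V^*$ with $n=n_B$ nonstandard. Here $\delta(B)\le r$, and $\beta=\delta(B)-\delta(F)$ is the standard part of $\log(1/\rho)/\log n$. Corollary 4.3, applied with $\varepsilon/4$, gives a contradiction.

Now let $B$ be a finite grid. We may assume $n_B\ge n_0$, by increasing $\alpha$. Put $\rho_0=\max_i|B_i|^{-1/c_i}$, so that $\rho_0^{c_i}|B_i|\ge1$ for all $i$. If $\rho\ge\rho_0$, then $\rho^{c_i}|B_i|\ge\rho/\rho_0$, since $c_i\ge1$. In that case, summing the inequalities in $(*)$ gives
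$$\|B'\|\le r\,n_B^{\varepsilon/2}\rho_0|B|\cdot\frac{|F\cap B'|}{|F|}.\tag{5}$$

Start with $F=E_b\cap B$. As long as $|F|\ge\rho_0|B|$, choose $B'$ by $(*)$ and replace $F$ by $F\setminus B'$. The ratios $|F\cap B'|/|F|$ that occur sum to at most $\sum_{m\le|B|}1/m\le1+r\log n_B$. Cover the remaining edges by singletons, each of which has $\|\cdot\|=r$. By (5), the total is at most
$$r\rho_0|B|\Big(n_B^{\varepsilon/2}(1+r\log n_B)+1\Big)=O\big(n_B^\varepsilon\rho_0|B|\big),$$
as needed. □

**Corollary 5.2.** *Theorems A′ and A hold.*

*Proof.* If $E_b\cap B$ is $k$-free, then every grid $B^p\subseteq E_b\cap B$ has a side of size less than $k$. Hence $|B^p|\le k\|B^p\|$, and Theorem A′ follows from Theorem B. For its last clause, take all $\lambda_i=1/r$.

For Theorem A, the admissible tuples are
$$c_1=d_1-\lambda(d_1-1),\qquad c_2=1+\lambda(d_2-1),\qquad\lambda\in[0,1].$$
Consider the quantity $mn\max(m^{-1/c_1},n^{-1/c_2})$. If $m\ge n^{d_1}$, it equals $m$ at $\lambda=0$. If $n\ge m^{d_2}$, it equals $n$ at $\lambda=1$. Otherwise $d_1d_2>1$, and by continuity there is $\lambda$ with $m^{1/c_1}=n^{1/c_2}=:z$. Since
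$$(d_2-1)c_1+(d_1-1)c_2=d_1d_2-1,$$
we have $z^{d_1d_2-1}=m^{d_2-1}n^{d_1-1}$. Thus $mn/z$ is the first summand in Theorem A. □

### 5.2. Dense relations

We use the Vapnik–Chervonenkis theorem in the following form (see [18, Chapter 5]). Given a family of sets of finite VC-dimension and $0<\xi\le1/2$, every non-empty finite set $P$ has a non-empty subset $P^*$ of size $O(\xi^{-3})$ such that
$$\left|\frac{|S\cap P^*|}{|P^*|}-\frac{|S\cap P|}{|P|}\right|\le\xi$$
for every member $S$ of the family. We call $P^*$ a *$\xi$-approximation* of $P$.

**Theorem 5.3.** *Theorem C holds, with $\Xi$ as in Section 4.1.*

*Proof.* For each fixed $D\in\mathbb N$, there is $n_0\ge2$ with the following property.

$(**)$ If $n\ge n_0$, $n_B\le n^D$ and $|E_b\cap B|\ge|B|/n$, then there are cells $\Delta_i$ with $\prod_i\Delta_i\subseteq E_b$ and $|\Delta_i\cap B_i|\ge n^{-c_i-\varepsilon}|B_i|$ for all $i$.

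Indeed, a nonstandard counterexample would contradict Corollary 4.3, applied with $\varepsilon/2$ and $F=E_b\cap B$, for which $\beta\le1$.

It remains to remove the bound on $n_B$. Let $d=\max_id_i$, and for $n\ge2$ put $\xi=n^{-d-2}/r$. For each $i$, consider the family consisting of all cells in the variable $x_i$ and all fibers of the relations $E_b$ in that variable. As $\mathcal M$ is NIP, it has finite VC-dimension. So it admits $\xi$-approximations of size at most $n^D$, for some $D$ independent of $n$. Take $n_0$ for this $D$.

Given $B$ and $\rho$, let $n=\max(n_0,\lceil2/\rho\rceil)$. Replace the sets $B_i$, one at a time, by $\xi$-approximations $B_i^*$. Each replacement changes the density of $E_b$ by at most $\xi$. Hence its density in $B^*$ is at least $\rho-r\xi\ge1/n$. Applying $(**)$ to $B^*$, we obtain cells with $\prod_i\Delta_i\subseteq E_b$ and
$$\frac{|\Delta_i\cap B_i|}{|B_i|}\ge n^{-c_i-\varepsilon}-\xi\ge\tfrac12\,n^{-c_i-\varepsilon}.$$
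Since $n\le3n_0/\rho$, we are done. □

### 5.3. Optimality

If $r=2$ and $d_1=d_2=d$, every admissible tuple satisfies $c_1+c_2=d+1$. The following thickened point–hyperplane incidence relation shows that this sum cannot be lowered in Theorem C.

**Proposition 5.4.** *Let $\mathcal M$ be the real field and $X_1=X_2=[0,1]^d$. There is a definable family $\{E_\rho\}_{0<\rho<1}$ with the following property. For every $\rho$ there is a finite grid $B$ with $|E_\rho\cap B|\ge\rho|B|/4$, such that every grid $B'\subseteq E_\rho\cap B$ satisfies $|B'|=O_d(\rho^{d+1}|B|)$.*

*Proof.* Write points as $x=(x',x_d)$, and let
$$E_\rho=\Big\{(x,y):\ \big|x_d-y_d-\tfrac1{2d}\langle x',y'\rangle\big|\le\rho\Big\}.$$
Considering the points with $y_d\le1/2$, we see that $E_\rho$ has volume at least $\rho/2$.

Suppose $K_1\times K_2\subseteq E_\rho$. The defining expression is affine in each of $x$ and $y$, so we may assume that $K_1,K_2$ are convex and compact. Let $K_1',K_2'$ be their projections to $\mathbb R^{d-1}$. The fibers of these projections have length at most $2\rho$. An alternating sum of four instances of the defining inequality gives
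$$|\langle p-p^*,q-q^*\rangle|\le8d\rho\qquad(p,p^*\in K_1',\ \ q,q^*\in K_2').$$
A convex body has volume comparable to that of a largest simplex inside it. For such simplices in $K_1'$ and $K_2'$, the product of the volumes is, up to a constant, the absolute value of the determinant of the matrix of inner products of their edge vectors. This is $O_d(\rho^{d-1})$. Therefore
$$\operatorname{vol}(K_1)\operatorname{vol}(K_2)=O_d(\rho^{d+1}).$$
Now take $B_1=B_2=\{\frac1m,\frac2m,\dots,1\}^d$. A convex set $K\subseteq[0,1]^d$ contains at most $(\operatorname{vol}(K)+O_d(1/m))\,m^d$ of these points. Both assertions follow if $m$ is large enough in terms of $\rho$. □

## 6. Open questions

We do not know whether the exponents in Theorem A are optimal when $d_1=d_2\ge3$. The class of distal structures leaves more room for examples than the real field does.

**Question 6.1.** Let $d\ge3$. Is there a relation on sets of dp-rank $d$, definable in a distal structure, which for some fixed $k$ induces $k$-free graphs with $n$ vertices and $n^{2d/(d+1)-o(1)}$ edges?

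Our proof finds large homogeneous grids, but it does not arrange them into a partition. In particular, it does not compute the regularity exponents asked for in [21].

**Question 6.2.** Let $\operatorname{dp-rk}(X)\le d$ and $\varepsilon>0$. Can $X$ be covered as in Fact 2.1 by $O(Q^{d+\varepsilon})$ sets?

Finally, the loss of $\varepsilon$ is inherent in the use of coarse dimension, whereas it can be avoided in the semialgebraic case [20].

**Question 6.3.** Can the factor $n_B^\varepsilon$ in Theorem A′ be replaced by a power of $\log n_B$? Can it be removed in the *global* problem of [12], where $E_b$ itself is $k$-free?
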